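# Every smooth strictly convex billiard has a large Weyl remainder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eswarathasan, Polterovich and Toth proved that the Weyl remainder of a smooth star-shaped planar domain is at least of order $\lambda^{1/2}$ on average, provided the billiard has a clean, length-isolated circle of periodic orbits. Generic domains have no such circle. We prove the lower bound $\lambda^{1/2-\varepsilon}$ for every smooth strictly convex domain, with no dynamical hypothesis. The bound holds for both signs of the remainder and on all intervals of length $\lambda^\varepsilon$, and the exponent $1/2$ is optimal. The proof also shows that the Marvizi–Melrose invariants are spectral invariants without the non-coincidence condition.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded domain with $C^\infty$ boundary of length $L$. We call it *strictly convex* if it is convex and the curvature of $\partial\Omega$ is positive. Let $\lambda_j^2$ be its Dirichlet or Neumann eigenvalues, and write
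$$N(\lambda)=\#\{\lambda_j\le\lambda\}=\frac{|\Omega|}{4\pi}\lambda^2\mp\frac{L}{4\pi}\lambda+R(\lambda),$$
with the minus sign in the Dirichlet case.

### Previous results

Confirming a prediction of Sarnak, Eswarathasan, Polterovich and Toth [EPT] proved
$$\frac1\lambda\int_\lambda^{2\lambda}|R(\tau)|\,d\tau\gg\lambda^{1/2}$$
for star-shaped domains whose billiard map has an invariant circle of periodic points that is clean, non-glancing and isolated in the length spectrum. This covers ellipses and domains of constant width. The hypothesis fails generically, since all periodic orbits of a generic domain are nondegenerate [PS].

Lazutkin and Terman [LT] showed by special examples that no bound $R=O(\lambda^{1-c})$ with $c>0$ holds for all convex domains. For an arbitrary strictly convex domain, the best lower bound I know of is $\gg1$. It comes from the singularity of the wave trace at $t=0$ [EPT, §2].

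### New results

Put $R_\pm=\max(\pm R,0)$ and
$$\mathcal R_\pm(\lambda,H)=\frac1H\int_\lambda^{\lambda+H}R_\pm(\tau)\,d\tau .$$
In Theorems 1 and 2, $\Omega$ is smooth and strictly convex, the boundary condition is Dirichlet or Neumann, and $0<\varepsilon\le1$ is arbitrary. The conclusions hold for both signs, all sufficiently large $\lambda$, and all $H\in[\lambda^\varepsilon,\lambda]$.

**Theorem 1.** *For every such $\Omega$,*
$$\mathcal R_\pm(\lambda,H)\ge\lambda^{1/2-\varepsilon}.$$
*If $\partial\Omega$ is real analytic, then $\mathcal R_\pm(\lambda,H)\ge c\,\lambda^{1/2}(\log\lambda)^{-2}$ with $c>0$.*

We also obtain the endpoint under weaker hypotheses than in [EPT].

**Theorem 2.** *Let $T>0$, $T\notin L\mathbb Z$. Suppose that all periodic orbits of length exactly $T$ have the same number $q$ of vertices and are local maxima, not necessarily strict, of the perimeter on $(\partial\Omega)^q$. If their vertices fill a subset of $\partial\Omega$ of positive measure, then $\mathcal R_\pm(\lambda,H)\ge c\,\lambda^{1/2}$ with $c>0$.*

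Theorem 2 needs no complete family, no cleanliness, and no gap in the length spectrum. For strictly convex domains it contains the theorem of [EPT]. Indeed, an invariant circle is non-contractible because the billiard map has no fixed point, so its orbits maximize length by the theorems of Birkhoff and Mather (see [Si]). Isolation forces $T\notin L\mathbb Z$, since lengths of periodic orbits accumulate at the positive multiples of $L$.

Let $L_q$ and $L_q-\Delta_q$ be the largest and smallest lengths of periodic orbits with $q$ vertices and winding number one. Marvizi and Melrose [MM] proved
$$\Delta_q=O(q^{-\infty}),\qquad L_q\sim L+\sum_{k\ge1}c_kq^{-2k},\qquad c_1<0. \tag{1.1}$$
They showed that the $c_k$ are spectral invariants under a *non-coincidence condition*: $L$ must not be a limit from below of lengths of other periodic orbits (see also [V]). We remove this condition.

**Corollary 3.** *Two smooth strictly convex domains with the same Dirichlet spectrum, or the same Neumann spectrum, have the same coefficients $c_k$.*

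The exponent $1/2$ in Theorem 1 cannot be increased, as a classical lattice point argument shows.

**Proposition 4.** *For the Dirichlet problem in the unit disk, $\lambda^{-1}\int_\lambda^{2\lambda}|R|=O(\lambda^{1/2}\log^2\lambda)$.*

Non-convex domains are not treated here, and I do not know whether the loss $\lambda^{-\varepsilon}$ is necessary.

### Method

By (1.1), at frequency $\lambda$ the billiard loops with $q=\lambda^a$ reflections behave like a family of periodic orbits of a single length, however small $a>0$ is. For fixed $q$, their contribution to the wave trace is described in [MM], [HZ] and [V]. We need a formula for the whole trace that is uniform in $q$. There are two main difficulties.

* The glancing region must be controlled at times that approach $L$ as $\lambda\to\infty$. In §4 we prove a quantitative form of propagation along gliding rays [AM], using commuting vector fields.
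* Other periodic orbits might cancel the contribution, and cancellations in the wave trace do occur [KV]. A quantitative Sard theorem shows that this can affect only a sparse set of $q$.

Besides (1.1) and Lazutkin's coordinates, the proofs of the theorems use three published results.

**(MRT)** If $\partial\Omega$ is analytic and strictly convex, then $\Delta_q\le Ce^{-cq}$ for some $c>0$ [MRT].

**(Y)** Let $\Phi$ be smooth near a compact set $\mathcal C\subset\mathbb R^2$, and let $k\ge2$. For $0<\xi\le1$, the set $\Phi(\mathcal C\cap\{|\nabla\Phi|\le\xi^{k-1}\})$ is covered by $O(\xi^{-2})$ intervals of length $\xi^k$ (Yomdin [Y]).

**(I)** Set $R=0$ on $(-\infty,0)$. There is a Schwartz function $\psi$ with $\hat\psi=1$ near $0$ such that $R*\psi$ is bounded (Ivrii [I]; see also [EPT, §2.2]).

## 2. Orbits near the boundary

Let $\gamma(s)$ be the counterclockwise arclength parametrization of $\partial\Omega$, with curvature $\kappa$. The orbit leaving $\gamma(s)$ at angle $\theta\in(0,\pi)$ to $\gamma'(s)$ has impacts $s=s_0<s_1<\cdots$, with $s_{n+1}-s_n<L$, and angles $\theta_n$. Put $\sigma_n=\cos\theta_n$ and $\sigma=\sigma_0$. Let $t_n$ be the length of the first $n$ chords, and let $\beta_n$ be the direction angle of the chord from $s_n$ to $s_{n+1}$. Differentiating the chord vectors gives
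$$dt_n=\sigma_n\,ds_n-\sigma\,ds,\qquad (t_{n+1}-t_n)\,d\beta_n=\sin\theta_n\,ds_n+\sin\theta_{n+1}\,ds_{n+1}. \tag{2.1}$$

**Lemma 5.** *Fix $K>0$. For sufficiently small $\theta$ and $0\le n\le K/\theta$,*
$$\theta_n\asymp\theta,\qquad s_n-s\asymp n\theta,\qquad t_n=(s_n-s)(1+O(\theta^2)),$$
$$\partial_\theta s_n\asymp n,\qquad(\partial_s-\partial_\sigma)s_n\asymp1+n/\theta .$$
*The constants in $\asymp$ do not depend on $K$. Each derivative of $(s_n,\theta_n)$ is $O(\theta^{-C})$, where $C$ depends on its order.*

*Proof.* Use Lazutkin's coordinates [La]
$$X=c\int_0^s\kappa^{2/3},\qquad Y=4c\,\kappa^{-1/3}\sin(\theta/2),\qquad c^{-1}=\int_0^L\kappa^{2/3}.$$
The billiard map is smooth up to $Y=0$ and has the form $(X+Y+O(Y^3),\,Y+O(Y^4))$.

Let $Y_0\asymp\theta$ be the initial value of $Y$, and put $Y=Y_0u$. On $\frac12\le u\le2$ the map is $(X+Y_0u,u)+O(\theta^3)$ in every $C^m$ norm. In particular it is the identity up to $O(\theta)$. By the discrete Gronwall inequality and induction on $m$, its iterates with $n\le K/\theta$ have bounded derivatives of every order near $u=1$. They differ from $(X+nY_0u,u)$ by $O(n\theta^3)$ in $C^1$. Hence
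$$Y_n=Y_0(1+O(\theta^2)),\qquad\partial_XX_n=1+O(\theta^2),\qquad\partial_YX_n=n(1+O(\theta^2)).$$
Also $(\partial_s-\partial_\sigma)X\asymp1$ and $(\partial_s-\partial_\sigma)Y\asymp1/\theta$, and each chord has length $1+O(\theta^2)$ times that of its arc. All the assertions follow. ∎

Fix a time $T_0\ge L$. We take $T_0=L$ except in the proof of Theorem 2. Fix $K$ large, so that $t_n\ge2T_0$ when $n\ge K/(2\theta)$.

For large $q$ and each $s$, Lemma 5 gives a unique $\theta\le K/q$ with $s_q=s+L$, and this $\theta$ is $\asymp1/q$. Let $\ell_q(s)$ be the length of the resulting loop. By (2.1), $\ell_q'=\sigma_q-\sigma$. So the extrema of $\ell_q$ are lengths of periodic orbits, and
$$L_q-\Delta_q\le\ell_q(s)\le L_q. \tag{2.2}$$
By (1.1), for $q\ge q_0$ these intervals lie at distance $\asymp q^{-2}$ from $L$ and are separated by gaps $\asymp q^{-3}$. By uniqueness, reversing the orientation of $\partial\Omega$ gives the same loops traversed backwards.

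## 3. Reduction to boundary wave packets

### Conventions

Put
$$h=1/\lambda,\qquad\delta=h^\alpha,\qquad\eta=\delta^4,\qquad0<\alpha\le1/8,\qquad D=-i\partial .$$
A family of smooth functions is *tame* if the functions and each of their derivatives are $O(\delta^{-C})$. Here $C$ may depend on the order of the derivative but not on $\alpha$.

An error is *negligible* if, for any prescribed $m$, it can be made $O(h^m)$ in $C^m$ by taking enough terms in the asymptotic expansions and then taking $\alpha$ small. Only one value of $m$ is needed in the end, so our conclusions hold for every sufficiently small fixed $\alpha$.

We use two standard facts about $\int e^{i\Phi/h}a$, where $\Phi$ and $a$ are tame and $a$ has bounded support [Hö, §7.7].

* If $|\nabla\Phi|\ge\delta^C$ on the support, the integral is negligible.
* In one variable, if $|\Phi'(r)|\ge\delta^C|r-r_c|$ and $r_c$ is a critical point, the stationary phase expansion holds with tame coefficients and negligible remainder.

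The usual proofs apply. At each order they involve only finitely many derivatives and finitely many divisions by these lower bounds.

### The trace

Let $x$ denote distance to the boundary. Set $Bw=w|_{\partial\Omega}$ and $B'w=\partial_xw|_{\partial\Omega}$ in the Dirichlet case, and interchange $B$ and $B'$ in the Neumann case.

For $f\in C_c^\infty(\mathbb R\times\partial\Omega)$, let $w$ solve $(\partial_t^2-\Delta)w=0$ with $Bw=f$ and $w=0$ for $t\ll0$. Put $\Lambda f=B'w$. By energy estimates, negligible data give a negligible solution on bounded time intervals.

Let $\phi_j$ be real orthonormal eigenfunctions and $u_j=B'\phi_j$. Green's formula gives $(\partial_t^2+\lambda_j^2)\langle w,\phi_j\rangle=\pm\langle f,u_j\rangle$, with the plus sign in the Dirichlet case. So at times after the support of $f$,
$$\Lambda f(t)=\pm\sum_ju_j\int\frac{\sin\lambda_j(t-t')}{\lambda_j}\langle f(t'),u_j\rangle\,dt'. \tag{3.1}$$

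As in [EPT], we use Rellich's identities. Put the origin in $\Omega$, and let $F>0$ be the scalar product of $\gamma$ with the outer normal. Then
$$2\lambda_j^2=\int Fu_j^2\,ds\quad\text{(Dirichlet)},\qquad 2\lambda_j^2=\int F\big(\lambda_j^2u_j^2-(\partial_su_j)^2\big)ds\quad\text{(Neumann)}.$$
Both follow by integrating over $y\in\Omega$ the divergence of $2(y\cdot\nabla\phi_j)\nabla\phi_j+(\lambda_j^2\phi_j^2-|\nabla\phi_j|^2)y$. Accordingly, set $\mathcal L=F$ in the Dirichlet case and $\mathcal L=D_sFD_s-FD_t^2$ in the Neumann case.

Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$. For $\delta\le T\le T_0$, define an operator on $\partial\Omega$ by
$$\mathcal Kv=\mathcal L\Lambda\big(\chi(t/\eta)e^{-it/h}v\big)\big|_{t=T}.$$
By (3.1) and Sobolev bounds for the $u_j$, its kernel is smooth, with derivatives of order $m$ bounded by $C_mh^{-C-m}$. Rellich's identities give
$$\operatorname{Tr}\mathcal K=\mathcal S(\lambda,T):=2\sum_j\lambda_j\int\chi(t/\eta)\,e^{-i\lambda t}\sin\lambda_j(T-t)\,dt. \tag{3.2}$$

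### Wave packets

Fix a real $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta^2=1$. For a fixed real $\mu$, and for $z\in\mathbb R/L\mathbb Z$ and $p\in\mathbb R$, put
$$v_{z,p}(s)=\eta^{-1/2}\zeta\Big(\frac{s-z}\eta\Big)e^{iS(s)/h},\qquad S(s)=p(s-z)+\frac\mu2(s-z)^2 .$$
For any bounded operator $A$, Plancherel's theorem gives
$$\operatorname{Tr}(\mathcal KA)=\frac1{2\pi h}\iint\langle\mathcal KAv_{z,p},v_{z,p}\rangle\,dz\,dp. \tag{3.3}$$
Integration by parts gives $\|\mathcal K^*v_{z,p}\|\le C_mh^{-C}|p|^{-m}$ for all $m$. So the region $|p|\ge1/h$ is negligible.

## 4. Glancing and elliptic packets

**Lemma 6.** *If $\operatorname{dist}(T,L\mathbb Z)\ge\delta$, then $\langle\mathcal Kv_{z,p},v_{z,p}\rangle=O(h^\infty)$, uniformly for $1-\delta^2\le p\le1/h$.*

*Proof.* We show that the wave stays close to the gliding ray $s=z+t$.

**Step 1: setup.** In the collar coordinates $(s,x)$, the operator $\Delta$ equals $\partial_x^2+(1-\kappa x)^{-2}\partial_s^2$ plus first-order terms. Take $0\le\chi_0(x)\le1$ supported in the collar and equal to $1$ for $x\le x_0$. Take $d\in C^\infty(\overline\Omega)$ positive in $\Omega$ and equal to $x$ near the boundary. The vector field $V=\chi_0\partial_s$ has length at most $1-cd$ for some $c>0$. Define
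$$Z_1=-ihV-p,\qquad Z_2=\chi_0(x)\,e^{2\pi i(s-z-t)/L}-1 .$$
Both operators preserve the condition $Bu=0$. For a constant $b\ge1$, put
$$P=h^2\big((\partial_t+b)^2-\Delta\big),\qquad\mathcal H=-h^2\Delta-1.$$
Take $h$ so small that $hb\le\delta^2$. In this proof the constants in $\lesssim$ are independent of $b$ and $p$, while those in $O(\cdot)$ may depend on $b$. Let $\|\cdot\|$ be the norm of $L^2(\mathbb R\times\Omega)$, and let $\|\cdot\|_2$ be the semiclassical $H^2$ norm.

**Step 2: elliptic estimates.** Let $u\in H^\infty(\mathbb R\times\Omega)$ satisfy $Bu=0$ and have time frequencies in $|hD_t+1|\le2\delta^2$. Put
$$\mathcal M(u)=\|Z_1u\|+\|Pu\|+\delta^2\|u\|.$$
The imaginary part of $P$ is $2hb\cdot hD_t$, and $P-\mathcal H=1-(hD_t-ihb)^2$. Together with elliptic regularity, this gives
$$hb\|u\|\le\|Pu\|,\qquad\|\mathcal Hu\|\lesssim\mathcal M(u),\qquad\|u\|_2\lesssim\|u\|+\|Pu\|. \tag{4.1}$$
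We claim that also
$$|p-1|\,\|u\|+\|d\cdot u\|_2\lesssim\mathcal M(u). \tag{4.2}$$

Since $\|h\nabla u\|^2=\|u\|^2+\langle\mathcal Hu,u\rangle$, we have
$$p\|u\|\le\|h\nabla u\|+\|Z_1u\|\le\|u\|+\|\mathcal Hu\|+\|Z_1u\|.$$
As $p\ge1-\delta^2$, this bounds the first term of (4.2).

Next, $|hVu|\ge(1-\delta^2)|u|-|Z_1u|$ pointwise. Hence
$$|h\nabla u|^2\ge(1+cd)|u|^2-C\delta^2|u|^2-C|u||Z_1u|.$$
Multiply by $d$, integrate, and compare with Green's identity
$$\int d\,|h\nabla u|^2=\int d\,|u|^2+\operatorname{Re}\langle\mathcal Hu,d\cdot u\rangle-h\operatorname{Re}\int\bar u\,\nabla d\cdot h\nabla u .$$
Since $h\le\delta^4$, we obtain $\|d\cdot u\|^2\lesssim\|d\cdot u\|\mathcal M(u)+\mathcal M(u)^2$. Therefore $\|d\cdot u\|\lesssim\mathcal M(u)$. Finally, $d\cdot u$ vanishes on the boundary and $\|\mathcal H(d\cdot u)\|\lesssim\mathcal M(u)$. Elliptic regularity now gives (4.2).

**Step 3: commutators.** Let $Q,Q'$ denote semiclassical differential operators of order at most two, with coefficients bounded independently of $b$ and $p$. The formula for $\Delta$ gives
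$$[P,Z_1]=h(d\cdot Q+\delta^2Q'),$$
$$[P,Z_2]=\tfrac{4\pi h}L(Z_2+1)\big((hD_t+1)+Z_1+(p-1)\big)+h(d\cdot Q+\delta^2Q').$$
By (4.1) and (4.2),
$$\|[P,Z_i]u\|\lesssim h\,\mathcal M(u),\qquad i=1,2. \tag{4.3}$$
Any $j$-fold commutator of $P$ with the $Z_i$ has the form $h^jQ$.

**Step 4: the source.** Let $w$ be the wave with boundary data $f=\chi(t/\eta)e^{-it/h}v_{z,p}$. Take $\chi_1(x)$ supported in $x<x_0$ and equal to $1$ near $0$. Put $\tilde f=\chi_1f$ in the Dirichlet case and $\tilde f=x\chi_1f$ in the Neumann case. Then $U=e^{-bt}(w-\tilde f)$ lies in $H^\infty$ and satisfies
$$BU=0,\qquad PU=G:=-e^{-bt}h^2(\partial_t^2-\Delta)\tilde f.$$
The function $G$ is explicit and is supported in $|t|,|s-z|\le\eta$. Since $h\le\eta^2$, each application of $Z_1$, $Z_2$ or $hD_t+1$ to it gains a factor $O(\eta)$. Thus $\|Z^IG\|=O(h^{-3}\eta^{|I|})$ for every word $Z^I$ of length $|I|$ in $Z_1,Z_2$.

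For the same reason, the part of $G$ with time frequencies $|hD_t+1|>\delta^2$ is $O(h^\infty)$ in all Sobolev norms. The same holds for $U$, by the bound $\|P^{-1}\|\le(hb)^{-2}$ and elliptic regularity. We discard these parts. Multiplication by $Z_2$ shifts $hD_t$ by $O(h)$, so Steps 2 and 3 apply to each $Z^IU$ for small $h$.

**Step 5: conclusion.** Set
$$E_k=\sum_{|I|\le k}\delta^{-2|I|}\|Z^IU\|,\qquad E_k'=h^{-1}\sum_{|I|\le k}\delta^{-2|I|}\|PZ^IU\|.$$
The difference $PZ^IU-Z^IG$ is a sum of $j$-fold commutators applied to terms $Z^{I'}U$ with $|I'|=|I|-j$. For $j=1$ use (4.3). For $j\ge2$ use (4.1) and $h^{j-1}\le\delta^{2j}$. This gives
$$E_k'\lesssim E_k+E_{k-1}'+O(h^{-4}).$$
By induction, $E_k'\le C_kE_k+O(h^{-4})$ with $C_k$ independent of $b$. On the other hand, $bE_k\le E_k'$ by (4.1). Choosing $b\ge2C_k$ gives $E_k=O(h^{-4})$. In particular,
$$\|Z_2^kU\|=O(h^{-4}\delta^{2k}).$$

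On the region $|t-T|,|s-z|\le2\eta$, $x\le x_0$, we have $|Z_2|\gtrsim\delta$ and $\tilde f=0$. So the $L^2$ norm of $w$ on this region is $O(h^{-4}\delta^k)$ for every $k$, that is, $O(h^\infty)$. All Sobolev norms of $w$ on bounded time intervals grow polynomially in $1/h$. By interpolation, all derivatives of $w$ are $O(h^\infty)$ at $t=T$, $|s-z|\le\eta$, $x=0$. ∎

## 5. Packets with many reflections

For $r\in J=[z-2\eta,z+2\eta]$, consider the orbit with $s_0=r$ and $\sigma=S'(r)$. A prime denotes $d/dr$, which is the derivative along $\partial_s+\mu\partial_\sigma$.

Call the packet *regular* if there is $M=O(1/\delta)$ such that the following hold uniformly on $J$:

* $\frac32T_0\le t_M\le C$;
* for $n\le M$, the functions $s_n,\theta_n$ are tame, $\sin\theta_n\gtrsim\delta$, and $1\lesssim|s_n'|\lesssim\delta^{-2}$;
* for $n<M$, $|\beta_n'|\gtrsim1$.

Here and below, tameness includes derivatives in $p$. Put
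$$\omega=i,\quad g_n=(\sin\theta_0\sin\theta_n)^{1/2}\qquad\text{(Dirichlet)},$$
$$\omega=-i,\quad g_n=(\sin^3\theta_n/\sin\theta_0)^{1/2}\qquad\text{(Neumann)}.$$
The next lemma is a quantitative form of the classical geometric optics construction.

**Lemma 7.** *Suppose the packet is regular. Let $f=e^{i(S(s)-t)/h}a(s,t)$, where $a$ is tame and supported in $|s-z|,|t|\le\eta$. For $\delta\le t\le T_0$, the function $\mathcal L\Lambda f$ is, up to a negligible error, a sum of terms supported on the arcs $s_n(J)$, $1\le n<M$. The value of the $n$-th term at $s_n(r)$ is*
$$\frac{2i}h\,e^{i(S(r)+t_n(r)-t)/h}A_n\big(r,t-t_n(r)\big),$$
*where $A_n$ is tame and $\operatorname{supp}A_n\subset\operatorname{supp}a$. If $s_m'>0$ for all $m\le n$, then*
$$A_n=\omega^nF(s_n)\,g_n\,(s_n')^{-1/2}a+h\cdot(\text{tame}). \tag{5.1}$$

*Proof.* Let $e_n=(\cos\beta_n,\sin\beta_n)$, let $e_n^\perp$ be its rotation by $\pi/2$, and put $\psi_n=S+t_n$. For $y\in\overline\Omega$ and $n<M$, define
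$$\Psi_n(y,r)=\psi_n+(y-\gamma(s_n))\cdot e_n=\psi_{n+1}+(y-\gamma(s_{n+1}))\cdot e_n,$$
$$W_n(t,y)=(2\pi h)^{-1/2}\int e^{i(\Psi_n-t)/h}\,b_n(r,t-\Psi_n)\,|\beta_n'|^{1/2}\,dr .$$
The amplitudes $b_n(r,u)$ will be supported where $(r,u+S(r))\in\operatorname{supp}a$. Each $W_n$ is a superposition of plane waves, so it solves the wave equation exactly. On $\overline\Omega$ it vanishes outside a fixed bounded time interval.

By (2.1), $\partial_r\Psi_n=\beta_n'\,(y-\gamma(s_n))\cdot e_n^\perp$. For $y\in\partial\Omega$, the distance from $y$ to the line of the chord is $\asymp|y-\gamma(s_n)|\,|y-\gamma(s_{n+1})|$, because circumradii of inscribed triangles are bounded above and below. The arcs $s_n(J)$ and $s_{n+1}(J)$ have length $O(\delta^2)$ and lie $\gtrsim\delta$ apart.

Consequently, the boundary values of $W_n$ and of its derivatives are negligible off these two arcs, and stationary phase applies on each arc. The second derivatives of the phase at the critical points are $\beta_n's_n'\sin\theta_n$ and $-\beta_n's_{n+1}'\sin\theta_{n+1}$ respectively. At $s_m(r)$, for $m=n$ and $m=n+1$, we get
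$$W_n=e^{\pm i\pi/4}\,|s_m'\sin\theta_m|^{-1/2}\,e^{i(\psi_m-t)/h}\,(b_n+\cdots)(r,t-\psi_m), \tag{5.2}$$
where the sign is that of the second derivative. The dots stand for positive powers of $h$ times differential operators applied to $b_n$. Their coefficients are tame uniformly in $n$. An expansion of the same form holds for $hD_xW_n$, with the extra factor $\sin\theta_n$ on the first arc and $-\sin\theta_{n+1}$ on the second.

Choose $b_0$, order by order, so that $BW_0=f$ on $J$. In the Neumann case all amplitudes then carry a common factor $h$, which we suppress in the recursion. For $n\ge1$, choose $b_n=\sum_kh^kb_{n,k}$ so that $BW_n+BW_{n-1}$ is negligible on $s_n(J)$. By (5.2), this amounts to
$$b_{n,k}=\omega_nb_{n-1,k}+\sum_{l=1}^k\big(\Gamma_{n,l}\,b_{n-1,k-l}+\tilde\Gamma_{n,l}\,b_{n,k-l}\big).$$
Here $\Gamma_{n,l}$ and $\tilde\Gamma_{n,l}$ are differential operators with tame coefficients, and $\omega_n$ is a constant of modulus one. So the corrections accumulate additively in $n$. As $M=O(1/\delta)$, induction on $k$ shows that the $b_{n,k}$ are tame uniformly in $n$. Supports are preserved.

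Thus $W=\sum_{n<M}W_n$ vanishes for $t\ll0$, and $BW-f$ is negligible for $t\le\frac54T_0$. By causality, $\Lambda f-B'W$ is negligible for $t\le T_0$. This gives the asserted form.

If $s_m'>0$ for $m\le n$, then $\beta_m'>0$ for $m<n$ by (2.1). By (5.2), each chord contributes a factor $-i$. Each reflection contributes $-1$ in the Dirichlet case and $+1$ in the Neumann case. The leading outgoing amplitude at $s_n$ is therefore
$$\omega^n\big(\sin\theta_0/(s_n'\sin\theta_n)\big)^{1/2}$$
times the initial one. In the Dirichlet case the initial amplitude is $a$, and applying $\mathcal LB'$ to the incoming and outgoing waves together gives the factor $2iF\sin\theta_n/h$. In the Neumann case the initial amplitude is $ha/(i\sin\theta_0)$, and the factor is $-2F\sin^2\theta_n/h^2$. Both cases give (5.1). ∎

## 6. A uniform trace formula

### A partition of phase space

Fix a small $\theta_*>0$. Take a smooth function $0\le\rho_+(\sigma)\le1$ equal to $1$ for $\sigma\ge\cos(\theta_*/4)$ and supported in $\sigma>\cos(\theta_*/2)$. Put $\rho_-(\sigma)=\rho_+(-\sigma)$.

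Every orbit has $t_M\ge2T_0$ for some $M$. This follows from Lemma 5 if the orbit comes close to glancing, and otherwise its chords are bounded below. At a given initial point, the covectors $ds_n$ and $d\beta_n$ are nonzero, because the billiard map is a diffeomorphism. Each of them annihilates $\partial_s+\mu\partial_\sigma$ for at most one $\mu$. So for all but finitely many $\mu$, all packets in a fixed neighbourhood of that point are regular.

By compactness, there is a finite partition
$$1=\rho_++\rho_-+\sum_\nu\rho_\nu(s,\sigma),\qquad0\le\rho_\nu\in C_c^\infty,$$
independent of $h$, such that the packets with a suitable $\mu=\mu_\nu$ are regular near $\operatorname{supp}\rho_\nu$.

We apply (3.3) to each operator $A=\rho(s,hD_s)$. We use $\mu=\mu_\nu$ for $\rho_\nu$ and $\mu=-1$ for $\rho_+$. Reversing the orientation of $\partial\Omega$ turns $\rho_-$ into $\rho_+$ and leaves $\mathcal K$ unchanged.

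The standard expansion for the action of a pseudodifferential operator gives $Av_{z,p}=e^{iS/h}\tilde a$ up to a negligible error. Here
$$\tilde a=\rho(s,S'(s))\,\eta^{-1/2}\zeta\big((s-z)/\eta\big)+h\cdot(\text{tame}),$$
and $\tilde a$ is supported where $|s-z|\le\eta$ and $(s,S'(s))\in\operatorname{supp}\rho$. There are no correction terms where $\rho$ is locally constant.

For $\rho_+$, the range $p\le\cos\theta_*$ is therefore negligible. So is the range $p\ge1-\delta^2$, by Lemma 6, provided $\operatorname{dist}(T,L\mathbb Z)\ge\delta$. In the remaining range $\delta\le\theta\le2\theta_*$, and the packets are regular by Lemma 5 and (2.1).

By Lemma 7, $\mathcal S(\lambda,T)$ is then, up to a negligible error, a sum over $\rho$, $n$ and $k$ of terms
$$\frac i{\pi h^2}\iiint e^{i(\Phi-T)/h}A_n(r,T-t_n)\,\eta^{-1/2}\zeta\Big(\frac{s-z}\eta\Big)\,ds\,dp\,dz . \tag{6.1}$$
Here $\sigma=p+\mu(r-z)$, $s=s_n(r,\sigma)-kL$, and
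$$\Phi(r,\sigma)=t_n+S(r)-S(s)=t_n-\sigma(s-r)-\tfrac\mu2(s-r)^2 .$$
On the support of the integrand,
$$|t_n-T|\le\eta,\qquad|s-r|\le2\eta. \tag{6.2}$$
By (2.1),
$$d\Phi=\big(\sigma_n-\sigma-\mu(s-r)\big)\,ds-(s-r)(d\sigma-\mu\,dr). \tag{6.3}$$
Since $s_n'\ne0$, the forms $ds$ and $d\sigma-\mu\,dr$ are independent. So the critical points of $\Phi$ are periodic points, and its critical values are the lengths of their orbits.

### Non-stationary terms

The terms coming from the $\rho_\nu$ involve a finite list $\mathfrak F$ of smooth phases, independent of $h$ and $T$. We consider each phase on the corresponding compact set $\operatorname{supp}\rho_\nu$. Such a term is negligible if
$$|\Phi-T|+|\nabla\Phi|\ge\delta\quad\text{on }\operatorname{supp}\rho_\nu. \tag{6.4}$$
Indeed, (6.2) gives $|\Phi-T|=O(\eta)$ on the support, so we can integrate by parts in $(r,\sigma)$.

### Loop terms

Suppose that, in the region considered, $s_m'>0$ for $m\le n$ and $-\partial_\sigma s_n\asymp s_n'$. Suppose also that the loops $s=r$ form a graph over $s$, and let $\ell(s)$ be their lengths. For fixed $z$ and $s$, (6.3) gives
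$$\partial_p\Phi=r-s,\qquad\partial_p^2\Phi=-\partial_\sigma s_n/s_n'\asymp1 .$$
The critical point is the loop at $s$, and there $\Phi=\ell(s)$. Apply stationary phase in $p$, use (5.1), and integrate in $z$. The term (6.1) becomes
$$\sqrt{\tfrac2\pi}\,e^{3\pi i/4}\omega^n\lambda^{3/2}\int e^{i\lambda(\ell-T)}\chi\Big(\frac{T-\ell}\eta\Big)\frac{\rho\,F\,g_n}{|\partial_\sigma s_n|^{1/2}}\,ds+O(\lambda^{1/2}\delta^{-C}). \tag{6.5}$$
For small $\alpha$ the error is $O(\lambda^{3/4})$.

**Proposition 8.** *There are $c_0>0$ and positive functions $a_q(s)\asymp q^{-2}$ such that the following holds for every sufficiently small $\alpha$. If $L-c_0\le T\le L-\delta$ and (6.4) holds for all $\Phi\in\mathfrak F$, then, uniformly in $T$,*
$$\mathcal S(\lambda,T)=e^{3\pi i/4}\lambda^{3/2}\sum_{q\ge q_0}\omega^q\int_0^Le^{i\lambda(\ell_q-T)}\chi\Big(\frac{T-\ell_q}\eta\Big)a_q\,ds+O(\lambda^{3/4}).$$
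*At most one summand is nonzero.*

*Proof.* Only $\rho_\pm$ contribute. Consider a nonzero term (6.1) for $\rho_+$. By (6.2) and Lemma 5, we have $k=1$ and $n\theta\asymp1$. In particular $n\ge q_0$, since $\theta_*$ is small.

Vary $\theta$ until the orbit becomes the loop at $r$. During this variation $s_n$ moves monotonically by at most $2\eta$. So (2.1) gives $|\ell_n(r)-T|\le3\eta$. It follows that $n^{-2}\asymp L-T\ge\delta$. Near $T$, the gaps between the intervals (2.2) are therefore $\gtrsim\delta^{3/2}$, which is much larger than $\eta$. Hence at most one value $n=q$ occurs.

On the support of this term, $\theta\asymp(L-T)^{1/2}$. For small $c_0$ we have $\rho_+=1$ there, and the support avoids both endpoints of $\cos\theta_*\le p\le1-\delta^2$. Lemma 5 gives $s_m'>0$ for $m\le q$ and
$$-\partial_\sigma s_q\asymp s_q'\asymp q^2 .$$
Thus $s_q$ increases with $r$ and decreases with $p$. For fixed $z$ and $s$, the equation $s_q=s+L$ therefore defines $r\in J$ on a single interval of values of $p$, which contains the critical point.

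So (6.5) applies, with $\ell=\ell_q$ and amplitude $Fg_q|\partial_\sigma s_q|^{-1/2}\asymp q^{-2}$. The piece $\rho_-$ gives the reversed loops. They have the same length, the same constant phase, and a positive amplitude of the same size. Adding the two amplitudes gives $a_q$. ∎

## 7. Proofs of the main results

The first lemma is a short-interval, two-sided form of Sarnak's lemma (see [EPT, §2.1]).

**Lemma 9.** *Let $\alpha\le\varepsilon/8$, let $\lambda^\varepsilon\le H\le\lambda$, and let $T$ lie in a fixed compact subset of $(0,\infty)$. Suppose that $|\mathcal S(\tau,T)|\ge\lambda\mathcal A$ for all $\tau\in[\lambda,2\lambda]$. If $\lambda$ and $\mathcal A$ are large enough, then $\mathcal R_\pm(\lambda,H)\ge c\,\mathcal A$.*

*Proof.* With $\eta=\tau^{-4\alpha}$, put $G_\tau(\xi)=i\xi e^{-i\xi T}\eta\,\hat\chi(\eta(\tau-\xi))$. By (3.2),
$$\mathcal S(\tau,T)=\sum_j\big(G_\tau(\lambda_j)+G_\tau(-\lambda_j)\big).$$
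The Fourier transform of $G_\tau$ vanishes near $0$, so $G_\tau'$ annihilates polynomials. Since $H\eta\gtrsim\lambda^{\varepsilon/2}$, the region $|\xi-\tau|\ge H/8$ contributes $O(\lambda^{-\infty})$. Integration by parts against $dN$ now gives
$$\lambda\mathcal A\lesssim\lambda\int_{|\xi-\tau|\le H/8}\frac{\eta\,|R(\xi)|}{(1+\eta|\xi-\tau|)^2}\,d\xi+O(\lambda^{-\infty}).$$
Integrating over $\tau\in[\lambda+3H/8,\lambda+5H/8]$ yields
$$\int_{\lambda+H/4}^{\lambda+3H/4}|R|\gtrsim H\mathcal A.$$

Take $\varphi\in C_c^\infty(0,1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[\frac14,\frac34]$. Put $\varphi_H(\xi)=\varphi((\xi-\lambda)/H)$. The function $\psi$ in (I) has integral one, and all its higher moments vanish. By Taylor's formula,
$$\int R\varphi_H=\int(R*\psi)\varphi_H+O(\lambda^{-\infty})=O(H).$$
Hence $2\int R_\pm\varphi_H=\int|R|\varphi_H\pm\int R\varphi_H\gtrsim H\mathcal A$. ∎

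Call $q\ge q_0$ *good* if $|\Phi-L_q|+|\nabla\Phi|\ge q^{-4}$ for every $\Phi\in\mathfrak F$, everywhere on its compact set.

**Lemma 10.** *For every $a>0$, all but $O(Q^a)$ of the integers in $[Q,2Q]$ are good.*

*Proof.* Apply (Y) with $\xi=Q^{-4/k}$. If $q\in[Q,2Q]$ is not good, then $L_q$ lies within $Q^{-4}$ of one of $O(Q^{8/k})$ intervals of length $Q^{-4}$. The numbers $L_q$ are $\gtrsim Q^{-3}$ apart, so each interval accounts for $O(1)$ values of $q$. Take $k$ large. ∎

**Proof of Theorem 1.** Fix a small $\alpha\le\varepsilon/8$. Suppose that $q$ is large and good, and that
$$q\le\lambda^{\alpha/4},\qquad2\lambda\Delta_q\le1. \tag{7.1}$$
Then Proposition 8 applies with $T=L_q$ at every frequency $\tau\in[\lambda,2\lambda]$. By (2.2), the cutoff $\chi$ in the $q$-th term equals $1$, and $\operatorname{Re}e^{i\tau(\ell_q-T)}\ge\cos1$. Hence
$$|\mathcal S(\tau,L_q)|\gtrsim\lambda^{3/2}q^{-2}. \tag{7.2}$$
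Lemma 9 gives $\mathcal R_\pm(\lambda,H)\gtrsim\lambda^{1/2}q^{-2}$.

In the smooth case, take $0<a<\alpha/4$. Lemma 10 provides a good $q\in[\lambda^a,2\lambda^a]$, and (7.1) holds by (1.1). Since $2a<\varepsilon$, the first assertion follows.

In the analytic case, choose a good $q\in[C\log\lambda,2C\log\lambda]$. For large $C$, (7.1) holds by (MRT). This gives the second assertion. ∎

**Proof of Theorem 2.** Take $T_0\ge\max(L,T)$. Recall that $t_n=(s_n-r)(1+O(\theta^2))$ near glancing and that $T\notin L\mathbb Z$. So for small $\theta_*$, (6.2) is impossible for the packets coming from $\rho_\pm$. For the same reason, the set $\mathcal P$ of periodic points of length $T$ is compact and disjoint from $\operatorname{supp}\rho_\pm$.

We claim that $\partial_\theta s_n>0$ on $\mathcal P$ for $1\le n\le q$. The Hessian of the perimeter at such an orbit is negative semidefinite. Its off-diagonal entries are nonnegative, and they are positive for adjacent vertices. By the Perron–Frobenius theorem, a nonzero null vector has no zero entry. So the Hessian is negative definite on variations that fix $s_0$.

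The numbers $y_n=\partial_\theta s_n$ satisfy $y_0=0$, $y_1>0$, and the linearized reflection law
$$k_{n-1}y_{n-1}+d_ny_n+k_ny_{n+1}=0.$$
Here the $d_n$ are the diagonal entries of the Hessian, and $k_n=\sin\theta_n\sin\theta_{n+1}/(t_{n+1}-t_n)>0$. Suppose $m\in[2,q]$ were the first index with $y_m\le0$. On the vector $(0,y_1,\dots,y_{m-1},0,\dots,0)$ the Hessian would take the value $-k_{m-1}y_{m-1}y_m\ge0$. This contradiction proves the claim.

We now adapt the partition of §6. Around points of $\mathcal P$, take $\mu_\nu$ so negative that $s_n'>0$ for $n\le q$. Take the neighbourhoods so small that the signs persist and the $q$-loops in each of them form a single graph. Around all other points, take neighbourhoods that miss $\mathcal P$.

A term (6.1) whose phase has no critical point with value $T$ satisfies (6.4) for small $h$, and so is negligible. Every remaining term has $n=q$ and is given by (6.5), with a local loop length $\ell^{(\nu)}$. Since $\eta\to0$, dominated convergence gives
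$$\lambda^{-3/2}\mathcal S(\lambda,T)\longrightarrow\sqrt{\tfrac2\pi}\,e^{3\pi i/4}\omega^q\sum_\nu\int_{\{\ell^{(\nu)}=T\}}\frac{\rho_\nu Fg_q}{|\partial_\sigma s_q|^{1/2}}\,ds .$$
The sum is positive, because the projection of $\mathcal P$ to $\partial\Omega$ has positive measure. Lemma 9 completes the proof. ∎

**Proof of Corollary 3.** Let $\Omega$ and $\tilde\Omega$ be isospectral. They have the same $L$ by (I), and the same $\mathcal S$ by (3.2). Define goodness of $q$ using the lengths $L_q$ of $\Omega$ and the phases of both domains. Lemma 10 still holds, so the good $q$ have density one.

Fix $A\ge4/\alpha$. For large good $q$, put $\lambda=q^A$. Then (7.2) holds, so the sum in Proposition 8 for $\tilde\Omega$ must have a nonzero term at $T=L_q$. By (1.1) and (2.2), there is $n=n(q)\asymp q$ with
$$L_q-\tilde L_n=O(q^{-4\alpha A}). \tag{7.3}$$
The map $q\mapsto n(q)$ is injective for large $q$, and $n(q)/q\to(\tilde c_1/c_1)^{1/2}$. Since its domain has density one, $\tilde c_1/c_1\ge1$. By symmetry, $\tilde c_1=c_1$.

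Now (7.3) gives $q^{-2}-n^{-2}=O(q^{-4})$, so $n=q$ for large $q$. As $A$ can be arbitrarily large, all coefficients in (1.1) agree. ∎

## 8. Sharpness of the exponent

**Proof of Proposition 4.** We use the classical reduction to lattice points (see [CdV]). Let $N_n(\lambda)$ count the zeros of the Bessel function $J_n$ in $(0,\lambda]$. Then $N(\lambda)=\sum_{|n|<\lambda}N_{|n|}(\lambda)$. For $0\le n<\lambda$, put
$$G_n=\frac{\sqrt{\lambda^2-n^2}-n\arccos(n/\lambda)}\pi+\frac14,\qquad\epsilon_n=\frac{3\lambda^2+2n^2}{24\pi(\lambda^2-n^2)^{3/2}} .$$
By [FLPS], $\lfloor G_n-\epsilon_n\rfloor\le N_n\le\lfloor G_n\rfloor$. In particular $N_n-\lfloor G_n\rfloor=O(1)$, because $\min(G_n,\epsilon_n)=O(1)$.

Let $\lambda\in[X,2X]$. We replace $N_n$ by $\lfloor G_n\rfloor$ and then use
$$\lfloor y\rfloor=y-\frac12+\sum_{1\le m\le X}\frac{\sin2\pi my}{\pi m}+O\Big(\min\Big(1,\frac1{X\operatorname{dist}(y,\mathbb Z)}\Big)\Big).$$
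In these two steps, the indices with $\lambda-n\le X^{1/2}$ cause a total error $O(X^{1/2})$.

On a range $\lambda-n\in[Y,2Y]$ with $Y\ge X^{1/2}$, we have
$$\partial_\lambda G_n=\pi^{-1}(1-n^2/\lambda^2)^{1/2}\asymp(Y/X)^{1/2},\qquad \epsilon_n\lesssim X^{1/2}Y^{-3/2}.$$
Hence $\int f(G_n)\,d\lambda\lesssim Y\int_0^1f$ on this range, for every $1$-periodic $f\ge0$. Summing over $n$ and dyadic $Y$, the remaining errors of the two steps have means $O(X^{1/4})$ and $O(\log X)$.

By the Euler–Maclaurin formula, $\sum_{|n|<\lambda}(G_{|n|}-\frac12)=\lambda^2/4-\lambda/2+O(1)$. These are the two Weyl terms.

Finally, for $n<n'<\lambda$, the derivative $\partial_\lambda(G_n-G_{n'})$ is monotone in $\lambda$ and $\gtrsim(n'^2-n^2)/X^2$. The first derivative test gives, uniformly in $m\ge1$,
$$\int_X^{2X}\Big|\sum_{0\le n<\lambda}e^{2\pi imG_n}\Big|^2d\lambda\lesssim X^2+\sum_{0\le n<n'\le2X}\frac{X^2}{n'^2-n^2}\lesssim X^2\log^2X .$$
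The Cauchy–Schwarz inequality and summation over $m\le X$ with weights $1/m$ finish the proof. ∎

## References

[AM] K. G. Andersson, R. B. Melrose, *The propagation of singularities along gliding rays*, Invent. Math. 41 (1977).

[CdV] Y. Colin de Verdière, *On the remainder in the Weyl formula for the Euclidean disk*, Sémin. Théor. Spectr. Géom. 29 (2010–2011), 1–13.

[EPT] S. Eswarathasan, I. Polterovich, J. A. Toth, *Smooth billiards with a large Weyl remainder*, Int. Math. Res. Not. (2016); arXiv:1304.6440.

[FLPS] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, *Uniform enclosures for the phase and zeros of Bessel functions and their derivatives*, SIAM J. Math. Anal. (2024); arXiv:2402.06956.

[HZ] H. Hezari, S. Zelditch, *One can hear the shape of ellipses of small eccentricity*, Ann. of Math. 196 (2022); arXiv:1907.03882.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

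[I] V. Ivrii, *Second term of the spectral asymptotic expansion of the Laplace–Beltrami operator on manifolds with boundary*, Funct. Anal. Appl. 14 (1980), 98–106.

[KV] I. Koval, A. Vig, *Silent orbits and cancellations in the wave trace*, arXiv:2408.09238.

[La] V. F. Lazutkin, *KAM Theory and Semiclassical Approximations to Eigenfunctions*, Springer, 1993.

[LT] V. F. Lazutkin, D. Ya. Terman, *Estimation of the remainder in the Weyl formula*, Funct. Anal. Appl. 15 (1981), 299–300.

[MM] S. Marvizi, R. Melrose, *Spectral invariants of convex planar regions*, J. Differential Geom. 17 (1982), 475–502.

[MRT] P. Martín, R. Ramírez-Ros, A. Tamarit-Sariol, *On the length and area spectrum of analytic convex domains*, Nonlinearity 29 (2016); arXiv:1410.1623.

[PS] V. Petkov, L. Stoyanov, *Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems*, 2nd ed., Wiley, 2017.

[Si] K. F. Siburg, *The Principle of Least Action in Geometry and Dynamics*, Lecture Notes in Math. 1844, Springer, 2004.

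[V] A. Vig, *The wave trace and Birkhoff billiards*, J. Spectr. Theory 12 (2022), 877–938.

[Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983), 495–515.
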